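# The Lévy–Gromov inequality without non-branching or reversibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Lévy–Gromov–Milman isoperimetric inequality on every CD(K,N) probability space. Geodesics may branch and the distance may be asymmetric. This removes the non-branching hypothesis of Cavalletti and Mondino, and it proves Ohta's conjecture for irreversible Finsler manifolds. The same argument gives the sharp differential inequality for the isoperimetric profile, in particular on collapsed RCD spaces.

## 1. Results

We work in the *forward metric spaces* of Kristály and Zhao [KZ]. The function $d:X\times X\to[0,\infty)$ vanishes exactly on the diagonal and satisfies the triangle inequality, and $d(x,y)/d(y,x)$ is bounded on each forward ball $\{d(o,\cdot)\le r\}$. The topology is that of the symmetrized metric, which we assume complete and separable. The Borel measure $m$ has full support and is finite on forward balls. This includes the usual metric measure spaces and all forward complete measured Finsler manifolds. We allow
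$$K\in\mathbb R,\qquad N\in(1,\infty]\cup(-\infty,0],$$
and read $1/(N-1)$ as $0$ when $N=\infty$. The condition CD(K,N) is recalled in §2.

Put $d(A,B)=\inf_{A\times B}d$ and $A^r=\{y:d(A,y)<r\}$. For Borel sets of finite measure let
$$m^+(E)=\liminf_{r\downarrow0}\frac{m(E^r\setminus E)}r,\qquad I(v)=\inf\{m^+(E):m(E)=v\}.$$

A *model* is a smooth positive function $h$ on a compact interval such that
$$(\log h)''+\frac{((\log h)')^2}{N-1}+K=0 .$$
For $D\in(0,\infty]$ and $v\in(0,1)$ let
$$I_{K,N,D}(v)=\inf\Big\{h(x):\ h\text{ a model on }[0,\ell],\ \ell\le D,\ \int_0^\ell h=1,\ \int_0^xh=v\Big\}.$$
This is E. Milman's model profile [M1, M2]. For $(K,N,D)=(N-1,N,\infty)$ it is the profile of the normalized measure $\sin^{N-1}t\,dt$ on $[0,\pi]$. For $K>0$ and $N=D=\infty$ it is the Gaussian profile.

### Previous results

- The inequality $I\ge I_{K,N,D}$ on weighted Riemannian manifolds is due to Milman [M1, M2], after Lévy, Gromov, Bakry–Ledoux and Bayle. Klartag [Kl] reproved it by needle decomposition.
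- Cavalletti and Mondino [CM] proved it for symmetric, *essentially non-branching* CD(K,N) spaces with $1<N<\infty$. Ambrosio and Mondino [AM] proved the Gaussian case on RCD(K,∞) spaces. Fathi and Violo [FV] record in 2026 that even the sharp Sobolev inequality is known only under essential non-branching.
- On Finsler manifolds with finite reversibility constant $\Lambda$, Ohta [O1, Theorem 1.3] proved $I\ge\Lambda^{-1}I_{K,N,D}$. He conjectured that $\Lambda^{-1}$ can be removed, and proved this when $K>0$ and $N=D=\infty$ [O2]. The sharp results of [BK, Ma, Kr] concern a different regime: $K=0$, infinite measure and Euclidean volume growth.
- The sharp differential inequality for the profile goes back to Bavard–Pansu and Bayle. Antonelli, Pasqualetto, Pozzetta and Semola [APPS] proved it for RCD(K,N) spaces with $m=\mathcal H^N$ and $\inf_xm(B(x,1))>0$. The collapsed case is listed as open in [P, §3].

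### New results

**Theorem A.** *Let $(X,d,m)$ satisfy CD(K,N), with $m(X)=1$ and $\sup d\le D\le\infty$. Then every Borel set $E$ with $0<m(E)<1$ satisfies*
$$m^+(E)\ge I_{K,N,D}(m(E)).$$

The bound is sharp for all $K,N,D$ and all volumes, because intervals weighted by models satisfy CD(K,N). Complete Finsler manifolds with $\mathrm{Ric}_N\ge K$ satisfy CD(K,N) [O1, §3]. So Theorem A proves Ohta's conjecture in its whole range, including $N\le0$, and it does not need $\Lambda<\infty$.

Let $I_*$ be the lower semicontinuous envelope of $I$ on $(0,m(X))$, and let $U=\{I_*>0\}$.

**Theorem B.** *Let $(X,d,m)$ satisfy CD(K,N) with $1<N\le\infty$. The measure may be infinite.*

1. *On $U$ we have, in the viscosity sense,*
$$I_*I_*''+\frac{(I_*')^2}{N-1}+K\le0.$$
*That is, every $C^2$ function touching $I_*$ from below at $v\in U$ satisfies this inequality at $v$.*
2. *If $N<\infty$, then $I=I_*$ on $U$.*
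3. *$U=(0,m(X))$ if $m(X)<\infty$, or if $d$ is symmetric and $\inf_xm(B(x,1))>0$.*

For $N<\infty$ and $\psi=I^{N/(N-1)}$, the inequality reads $\psi''\le-\frac{KN}{N-1}\psi^{(2-N)/N}$.

For symmetric $d$, the perimeter is the $L^1$-relaxation of $m^+$ [ADG, Theorem 3.6], so the profile defined by perimeter lies between $I_*$ and $I$. Theorem B therefore extends the differential inequality of [APPS] to all CD(K,N) spaces with $\inf_xm(B(x,1))>0$, including collapsed RCD spaces.

**Corollary C.** *Let $d$ be symmetric, $m(X)=1$ and $2<N<\infty$, and assume CD(N−1,N). Then every Lipschitz function $f$ satisfies the sharp Sobolev inequality*
$$\|f\|_{2N/(N-2)}^2\le\|f\|_2^2+\frac4{N(N-2)}\int(\operatorname{lip}f)^2\,dm.$$

We use the global CD(K,N) condition throughout, and we do not discuss equality cases.

### Method

From [KZ] we take the principle that the symmetrized metric should supply only topology and compactness, while quantitative estimates come from optimal transport for the asymmetric cost $d^2$. We always transport from inside $E$ to outside $E$. No geodesic is reversed, and no needle decomposition is used.

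The main step (§3) bounds the mass that must be deleted from two sets to increase their distance slightly. It is a weighted max-flow/min-cut argument. We then iterate this step, choosing the weights so that the losses on both sides stay below those of a model (§§4–5).

Optimizing over the thicknesses of two layers, as in (2.3), is a device used on needles in [CM]. The choice of weights in §5 is in the spirit of Blackwell's approachability theorem [B].

## 2. The curvature-dimension condition

Let $\kappa=K/(N-1)$, and let $\mathsf s$ solve $\mathsf s''+\kappa\mathsf s=0$ with $\mathsf s(0)=0$, $\mathsf s'(0)=1$. Put $D_*=\pi/\sqrt\kappa$ if $\kappa>0$, and $D_*=\infty$ otherwise. For $0<t<1$ and $0\le r<D_*$ set
$$\sigma_t(r)=\frac{\mathsf s(tr)}{\mathsf s(r)},\qquad \tau_t(r)=t^{1/N}\sigma_t(r)^{1-1/N}\quad(N\ne0,\infty),$$
with $\sigma_t(0)=t$. Both coefficients are $+\infty$ for $r\ge D_*$.

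Call $z$ a *$t$-point* of $(x,y)$ if $d(x,z)=t\,d(x,y)$ and $d(z,y)=(1-t)d(x,y)$. Let $Z_t(\Gamma)$ be the set of $t$-points of pairs in $\Gamma\subset X\times X$. If $\Gamma$ is compact, then $\{(t,z):z\in Z_t(\Gamma)\}$ is closed.

We need only the following weak form of CD(K,N). Let $\mu_i=\rho_im$, $i=0,1$, be compactly supported probability measures with bounded densities, and let $0<t<1$. Then there are a $d^2$-optimal coupling $\pi$ and a measure $\mu_t$, which is the law of a random $t$-point of an optimally coupled pair, with the following property. Writing $\mu_t=\rho_tm$:

- if $1<N<\infty$, then
$$\int\rho_t^{1-1/N}dm\ge\int\big[\tau_{1-t}(d(x,y))\rho_0(x)^{-1/N}+\tau_t(d(x,y))\rho_1(y)^{-1/N}\big]d\pi,$$
and in this case $\mu_t$ may also have a singular part;
- if $N<0$, the reverse inequality holds;
- if $N=\infty$, then $\mathrm{Ent}(\mu_t)\le(1-t)\mathrm{Ent}(\mu_0)+t\,\mathrm{Ent}(\mu_1)-\frac K2t(1-t)\int d^2\,d\pi$, where $\mathrm{Ent}(\rho m)=\int\rho\log\rho\,dm$;
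- if $N=0$, then $\|\rho_t\|_\infty\le\operatorname{ess\,sup}_\pi\max\big\{\frac{\sigma_{1-t}(d)}{1-t}\rho_0(x),\frac{\sigma_t(d)}t\rho_1(y)\big\}$.

This follows from the definitions of Sturm [S], Lott–Villani [LV], Kristály–Zhao [KZ] and Ohta [O1] in their respective settings.

Define a positively $1$-homogeneous function of $V_0,V_1>0$ by
$$B_t^r(V_0,V_1)=\begin{cases}\big(\tau_{1-t}(r)V_0^{1/N}+\tau_t(r)V_1^{1/N}\big)^N,&N\neq0,\infty,\\ V_0^{1-t}V_1^te^{Kt(1-t)r^2/2},&N=\infty,\\ \min\{(1-t)V_0/\sigma_{1-t}(r),\ tV_1/\sigma_t(r)\},&N=0.\end{cases}$$
Suppose that $\rho_i\le1/V_i$, and that *every* optimal coupling is carried by a compact set $\Gamma$ on which $0<r\le d\le r+S<D_*$. Then $\mu_t$ is carried by $Z_t(\Gamma)$. Jensen's inequality, or the supremum bound if $N=0$, gives
$$m(Z_t(\Gamma))\ge(1-\omega(S))\,B_t^r(V_0,V_1).\tag{2.1}$$
Here the function $\omega$ depends only on $K,N,r$, and $\omega(S)\to0$ as $S\to0$.

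For $N\ne\infty$, the models are the functions $h=j^{N-1}$ with $j>0$ and $j''+\kappa j=0$. Hence a model interval has length less than $D_*$. For $0<r<D_*$ and $h_0,h_1>0$ there is a unique model $H$ on $[0,r]$ with end values $h_0,h_1$:
$$H(tr)=\begin{cases}\big(\sigma_{1-t}(r)h_0^{1/(N-1)}+\sigma_t(r)h_1^{1/(N-1)}\big)^{N-1},&N\ne\infty,\\ h_0^{1-t}h_1^te^{Kt(1-t)r^2/2},&N=\infty.\end{cases}\tag{2.2}$$
Write $M_r(h_0,h_1)=\int_0^rH$. For each $t\in(0,1)$ there are $\alpha_0,\alpha_1>0$ with
$$\frac{B^r_t(\alpha_0h_0,\alpha_1h_1)}{(1-t)\alpha_0+t\alpha_1}=H(tr).\tag{2.3}$$
Indeed, take $\alpha_0=\alpha_1=1$ if $N=\infty$. Otherwise take $(1-t)\alpha_0=\sigma_{1-t}(r)h_0^{1/(N-1)}$ and $t\alpha_1=\sigma_t(r)h_1^{1/(N-1)}$. The numerator is then the $N$-th power of the denominator.

From now on $(X,d,m)$ satisfies CD(K,N).

## 3. The cost of increasing a distance

We use the convention $d(A,B)=\infty$ if either set is empty.

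**Lemma 1.** *Let $0<r<D_*$ and $p_0,p_1>0$. Let $A_0,A_1$ be compact with $d(A_0,A_1)\ge r$. Put*
$$C(s)=\inf\Big\{\sum_{i=0,1}p_i\,m(A_i\setminus A_i'):\ A_i'\subset A_i\text{ compact},\ d(A_0',A_1')\ge r+s\Big\}.$$
*Then*
$$\limsup_{s\downarrow0}\frac{C(s)}s\le\frac{m(\{0<d(A_0,\cdot)<r\})}{M_r(1/p_0,1/p_1)}.$$

*Proof.* We may assume that both sets are nonempty. Let $u=d(A_0,\cdot)$, and let $\nu$ be the push-forward under $u$ of $m|_{\{0<u<r\}}$. It is a finite measure on $(0,r)$. Suppose $\gamma>0$ and $C(s)\ge\gamma s$ along a sequence $s\downarrow0$. We must show that $\nu((0,r))\ge\gamma M_r(1/p_0,1/p_1)$.

Fix $\alpha_0,\alpha_1,\eta>0$. Choose a $C^1$ function $\theta$ with $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,\infty)$ and $0\le\theta'\le1+\eta$. For small $s$ in the sequence put
$$\varepsilon_i=\alpha_is^{3/2},\qquad S=s+\frac{s^2}{2r}+\varepsilon_0+\varepsilon_1 .$$
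Then $S/s\to1$ and $S^2=o(s^{3/2})$.

**Step 1: a variational problem.** On $A_0\times A_1$ let $c=(d^2-r^2)/(2r)\ge0$. Call a pair of continuous functions $f_i:A_i\to\mathbb R$ *admissible* if $f_0(x)+f_1(y)\le c(x,y)$ everywhere. For $\zeta\ge0$ let $V(\zeta)$ be the infimum over admissible pairs of
$$L_\zeta(f_0,f_1)=p_0\int_{A_0}\theta\Big(\frac{\zeta-f_0}{\varepsilon_0}\Big)dm+p_1\int_{A_1}\theta\Big(\frac{-f_1}{\varepsilon_1}\Big)dm .$$

The infimum is attained. To see this, make the following replacements in order:

- replace $(f_0,f_1)$ by $(\min(f_0,\zeta),\min(f_1,0))$;
- replace $f_0$ by $\max(f_0,0)$;
- replace $f_1$ by $\min_x[c(x,\cdot)-f_0(x)]$;
- replace $f_0$ by $\min_y[c(\cdot,y)-f_1(y)]$.

Each replacement preserves admissibility and does not increase $L_\zeta$. The resulting pairs are uniformly bounded and equicontinuous, so the Arzelà–Ascoli theorem applies.

The function $V$ is Lipschitz, and $V(0)=0$. For any admissible pair, the compact sets $A_0'=\{f_0\ge S-\varepsilon_0\}$ and $A_1'=\{f_1\ge-\varepsilon_1\}$ satisfy $c\ge s+s^2/(2r)$ on their product. This means $d(A_0',A_1')\ge r+s$. The integrands of $L_S$ equal $1$ outside these sets, so
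$$V(S)\ge C(s)\ge\gamma s.$$
Hence there is $\zeta\in(0,S)$ at which $V$ is differentiable and $T:=V'(\zeta)\ge\gamma s/S$. Fix a minimizer $(f_0,f_1)$ of $L_\zeta$.

**Step 2: the minimizer is a pair of Kantorovich potentials.** Define
$$\mu_0=\frac{p_0}{T\varepsilon_0}\theta'\Big(\frac{\zeta-f_0}{\varepsilon_0}\Big)m|_{A_0},\qquad \mu_1=\frac{p_1}{T\varepsilon_1}\theta'\Big(\frac{-f_1}{\varepsilon_1}\Big)m|_{A_1}.$$
The function $\zeta'\mapsto L_{\zeta'}(f_0,f_1)$ touches $V$ from above at $\zeta$. Its derivative there is therefore $T$, which says that $\mu_0(A_0)=1$.

The admissible pairs form a convex set. Differentiating $L_\zeta$ along the segment towards any admissible $(g_0,g_1)$ gives
$$\int g_0\,d\mu_0+\int g_1\,d\mu_1\le\int f_0\,d\mu_0+\int f_1\,d\mu_1 .$$
The choices $(g_0,g_1)=(f_0\pm1,f_1\mp1)$ show that $\mu_1(A_1)=1$.

The costs $c$ and $d^2$ have the same optimal couplings. By Kantorovich duality, every optimal coupling of $\mu_0,\mu_1$ is carried by the compact set
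$$\Gamma=\{(x,y):\ f_0(x)+f_1(y)=c(x,y),\ \ \zeta-\varepsilon_0\le f_0(x)\le\zeta,\ \ -\varepsilon_1\le f_1(y)\le0\}.$$
On $\Gamma$ we have $0\le d-r\le c\le S$. The density of $\mu_i$ is at most $(1+\eta)p_i/(T\varepsilon_i)$. So (2.1) gives
$$m(Z_t(\Gamma))\ge(1-\omega(S))\frac{Ts^{3/2}}{1+\eta}\,B^r_t\Big(\frac{\alpha_0}{p_0},\frac{\alpha_1}{p_1}\Big).\tag{3.1}$$

**Step 3: overlap of the sets $Z_t(\Gamma)$.** Let $t\le t'$. Suppose that $z$ is a $t$-point of $(x,y)\in\Gamma$ and a $t'$-point of $(x',y')\in\Gamma$. Put $l=d(x,y)$ and $l'=d(x',y')$. The triangle inequality through $z$ gives
$$r\le d(x,y')\le tl+(1-t')l'\le r+S.$$
Whenever $r\le d\le r+S$, we have $c-S^2/(2r)\le d-r\le c$. Therefore
$$\begin{aligned}(t'-t)r&\le t(l-r)+(1-t)(l'-r)-(d(x,y')-r)\\&\le t\,c(x,y)+(1-t)c(x',y')-c(x,y')+\tfrac{S^2}{2r}\\&\le(1-t)\big(f_0(x')-f_0(x)\big)+t\big(f_1(y)-f_1(y')\big)+\tfrac{S^2}{2r}\\&\le(1-t)\varepsilon_0+t\varepsilon_1+\tfrac{S^2}{2r}.\end{aligned}\tag{3.2}$$
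The third line uses equality on $\Gamma$ and admissibility at $(x,y')$.

Moreover $r-(1-t)l\le u(z)\le tl$, so $|u-tr|\le S$ on $Z_t(\Gamma)$.

**Step 4: integration in $t$.** Fix $[t_0,t_1]\subset(0,1)$, and let $\bar\alpha$ be the maximum of $(1-t)\alpha_0+t\alpha_1$ on this interval. By (3.2), for each $z$ the set of $t\in[t_0,t_1]$ with $z\in Z_t(\Gamma)$ has diameter at most $(\bar\alpha s^{3/2}+S^2/(2r))/r$. Fubini's theorem gives, for small $s$,
$$r\int_{t_0}^{t_1}m(Z_t(\Gamma))\,dt\le\Big(\bar\alpha s^{3/2}+\frac{S^2}{2r}\Big)\,\nu([t_0r-S,\,t_1r+S]).$$
Insert (3.1), divide by $s^{3/2}$, and let $s\to0$ and then $\eta\to0$. We obtain
$$\gamma r\int_{t_0}^{t_1}B_t^r(\alpha_0/p_0,\alpha_1/p_1)\,dt\le\bar\alpha\,\nu([t_0r,t_1r]).$$

This holds for all $\alpha_0,\alpha_1,t_0,t_1$, with the same $\nu$ and $\gamma$. Suppose that the distribution function of $\nu$ is differentiable at $t_0r$. Choose $\alpha_0,\alpha_1$ from (2.3) with $t=t_0$ and $h_i=1/p_i$, and let $t_1\downarrow t_0$. It follows that the derivative at $t_0r$ is at least $\gamma H(t_0r)$. This holds for almost every $t_0$, and integration gives $\nu((0,r))\ge\gamma M_r(1/p_0,1/p_1)$. ∎

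## 4. The balance point of a model

This section is one-dimensional. Let $h$ be a model on $[0,\ell]$, with $h=j^{N-1}$ if $N\neq\infty$. For $0\le a<b\le\ell$ and $x\in[a,b]$ put
$$w(x)=\frac{\mathsf s(x-a)\,j(b)}{\mathsf s(b-a)\,j(x)},\qquad\text{so that}\qquad 1-w(x)=\frac{\mathsf s(b-x)\,j(a)}{\mathsf s(b-a)\,j(x)}.$$
If $N=\infty$, put $w(x)=(x-a)/(b-a)$. Define the smooth function
$$W(a,b)=\frac{\int_a^bwh}{\int_a^bh}\in(0,1).$$

Solve, backwards from $r=\ell$, the system
$$a'(r)=-(1-W(a,b)),\qquad b'(r)=W(a,b),\qquad a(\ell)=0,\quad b(\ell)=\ell .$$
The intervals $[a(r),b(r)]$ are nested and have length $r$, so the solution exists on $(0,\ell]$. As $r\downarrow0$ they shrink to a point $x_*\in(0,\ell)$, which we call the *balance point* of $h$. For other intervals we define it by translation.

The balance point is unchanged when $h$ is multiplied by a constant, and it is equivariant under reflection. It depends continuously on the interval and on the end values of $h$. Indeed, $a(r)$ does so for each fixed $r>0$, and $|x_*-a(r)|\le r$.

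Put
$$G_0(r)=\int_{a(r)}^{x_*}h,\qquad G_1(r)=\int_{x_*}^{b(r)}h,\qquad G=G_0+G_1 .$$
These functions are positive, with $G_0'=(1-W)h(a)>0$ and $G_1'=Wh(b)>0$.

**Lemma 2.** *For all $p_0,p_1>0$ and $0<r\le\ell$,*
$$\frac{G(r)}{M_r(1/p_0,1/p_1)}\le p_0G_0'(r)+p_1G_1'(r).$$

*Proof.* Let $q_0=p_0h(a)$ and $q_1=p_1h(b)$. By (2.2), the model on $[a,b]$ with end values $1/p_0,1/p_1$ equals $h$ times a power mean of $1/q_0$ and $1/q_1$. This mean has weights $1-w,w$ and exponent $1/(N-1)\ge-1$, so it dominates the harmonic mean. By Jensen's inequality,
$$M_r(1/p_0,1/p_1)\ge\int_a^b\frac{h}{(1-w)q_0+wq_1}\ge\frac{G(r)}{(1-W)q_0+Wq_1}.\qquad∎$$

**Lemma 3.** *For $0<\ell<D_*$ and $0<v<1$ there is a model $h$ on $[0,\ell]$ with $\int_0^\ell h=1$ and $\int_0^{x_*}h=v$.*

*Proof.* The fraction $v_*=\int_0^{x_*}h\big/\int_0^\ell h$ is a continuous function of the ratio $h(\ell)/h(0)\in(0,\infty)$. By reflection and the intermediate value theorem, it suffices to show that $v_*\to0$ as this ratio tends to $\infty$. All constants below are independent of the ratio.

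*Case $1<N<\infty$.* Take $j(x)=\mathsf s(x)+\delta\,\mathsf s(\ell-x)$ with $\delta\downarrow0$. Then $j(x)$ is comparable to $x+\delta$, so $\int_0^\ell j^{N-2}$ stays bounded. Fix $r_0\in(0,\ell)$. For $r\ge r_0$, both $\int_a^bh$ and $\mathsf s(b-a)$ are bounded below. The formula for $1-w$ therefore gives
$$-a'=1-W\le C(r_0)(a+\delta).$$
By Gronwall's inequality, $a(r_0)\to0$. Since $x_*\le a(r_0)+r_0$ and $r_0$ is arbitrary, $x_*\to0$. The normalized densities are uniformly bounded, so $v_*\to0$.

*Case $N=\infty$.* Take $h(x)=e^{\xi x-Kx^2/2}$ with $\xi\to\infty$. For large $\xi$ this function is increasing, so $W\ge1/2$. Hence $x_*=\ell-\int_0^\ell W\,dr\le\ell/2$. The normalized measures concentrate at $\ell$, so $v_*\to0$.

*Case $N\le0$.* Take $j(x)=\mathsf s(\ell-x)+\delta\,\mathsf s(x)$ with $\delta\downarrow0$. It is comparable to $\ell-x+\delta$. Since $N-1\le-1$, the normalized measures again concentrate at $\ell$. So it suffices to keep $x_*$ away from $\ell$.

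Put $\beta=\ell-b+\delta\le\ell+1$, and let $r\ge\ell/2$. On the interval of length $\beta\ell/(4\ell+4)$ ending at $b$, we have $w\ge c$ and $h\ge c\beta^{N-1}$. Thus $\int_a^bwh\ge c\beta^N$. On the other hand,
$$\int_a^bh\le C\int_\beta^{\ell+1}z^{N-1}dz\le C\beta^N\log\frac{\ell+1}\beta\le C'\beta^{N-1/2}.$$
Hence $-\beta'=W\ge c'\sqrt\beta$ on $[\ell/2,\ell]$. Integration gives $\beta(\ell/2)\ge(c'\ell/4)^2$, and so $x_*\le\ell+\delta-(c'\ell/4)^2$. ∎

## 5. A separation theorem

The next statement replaces the Heintze–Karcher inequality. It applies to arbitrary sets, so no existence or regularity theory for isoperimetric regions is needed.

**Theorem 4.** *Let $h$ be a model on $[0,\ell]$ with balance point $x_*$. Let $E\subset X$ be a Borel set with $m(E)<\infty$ and $m^+(E)<h(x_*)$. Then there is a compact, possibly empty, set $A\subset E$ with*
$$m(E\setminus A)<\int_0^{x_*}h,\qquad m(A^\ell\setminus E)<\int_{x_*}^\ell h .$$

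*Proof.* Fix $\lambda\in(0,1)$ with $m^+(E)<\lambda h(x_*)$. Since $G(r)/r\to h(x_*)$, we can choose $r_0\in(0,\ell)$ with
$$m(E^{r_0}\setminus E)<\lambda G(r_0),\qquad G(r_0)<\frac{1-\lambda}2\min_iG_i(\ell).\tag{5.1}$$
By inner regularity, choose first a compact set $F_0\subset E$, and then, with $\Omega=(F_0)^\ell$, a compact set $F_1\subset\Omega\setminus E^{r_0}$, so that
$$m(E\setminus F_0)+m(\Omega\setminus(E\cup F_1))\le\lambda G(r_0).\tag{5.2}$$
This is possible because $\Omega$ lies in a forward ball and so has finite measure. Note that $d(F_0,F_1)\ge r_0$.

Fix a large integer $k$. For $r\in[r_0,\ell]$ and $x_0,x_1>0$ define
$$\Phi(r,x_0,x_1)=\frac{y_0^k+y_1^k}{G_0(r)^2G_1(r)^2},\qquad y_i=\frac{x_i}{G_i(r)}.$$
To compact sets $A_i\subset F_i$ attach the numbers
$$x_i=\lambda G_i(r_0)+m(F_i\setminus A_i).$$
Let $\mathcal S$ be the set of triples $(r,A_0,A_1)$ with $r\in[r_0,\ell]$, $d(A_0,A_1)\ge r$ and
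$$\Phi(r,x_0,x_1)\le\frac{2\lambda^k}{G_0(r_0)^2G_1(r_0)^2}.\tag{5.3}$$
It contains $(r_0,F_0,F_1)$.

Order $\mathcal S$ by increasing $r$ and decreasing sets. Every chain has an upper bound, given by the supremum of the radii and the intersections of the sets. Here we use the continuity of $\Phi$, and the fact that the measure of the intersection of a chain of compact sets is the infimum of their measures. By Zorn's lemma there is a maximal element $(r,A_0,A_1)$. We claim that $r=\ell$.

Suppose that $r<\ell$. The set $\{0<d(A_0,\cdot)<r\}$ lies in $\Omega\setminus(A_0\cup A_1)$. By (5.2), its measure is at most
$$x_0+x_1\le\bar y\,G(r),\qquad \bar y=\max(y_0,y_1).$$
Apply Lemmas 1 and 2 with $p_i=\partial\Phi/\partial x_i>0$. For small $s>0$ they give compact sets $A_i'\subset A_i$ with $d(A_0',A_1')\ge r+s$, whose losses $\Delta_i=m(A_i\setminus A_i')$ satisfy
$$p_0\Delta_0+p_1\Delta_1\le s\,\bar y\,(p_0G_0'+p_1G_1')+o(s).$$
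In particular $\Delta_i=O(s)$. So in passing to $(r+s,A_0',A_1')$, the increment of $\Phi$ is at most $sQ+o(s)$, where
$$Q=\partial_r\Phi+\bar y\sum_ip_iG_i'=\frac1{G_0^2G_1^2}\sum_{i}\frac{G_i'}{G_i}\Big[ky_i^{k-1}(\bar y-y_i)-2(y_0^k+y_1^k)\Big].$$
By convexity, $ky_i^{k-1}(\bar y-y_i)\le\bar y^k-y_i^k\le y_0^k+y_1^k$. Hence $Q<0$, and $(r+s,A_0',A_1')\in\mathcal S$ for small $s$. This contradicts maximality.

Thus $r=\ell$, and (5.3) gives
$$y_i\le\lambda\Big(\frac{2\,G_0(\ell)^2G_1(\ell)^2}{G_0(r_0)^2G_1(r_0)^2}\Big)^{1/k}\le\frac{1+\lambda}2,$$
provided $k$ was chosen large enough. Take $A=A_0$, and note that $A^\ell\subset\Omega\setminus A_1$. By (5.2) and (5.1),
$$m(E\setminus A)\le G(r_0)+x_0<G_0(\ell),\qquad m(A^\ell\setminus E)\le G(r_0)+x_1<G_1(\ell).\qquad∎$$

## 6. Proof of Theorem A

Let $v=m(E)$. Suppose that $m^+(E)<\lambda I_{K,N,D}(v)$ for some $\lambda\in(0,1)$, and put $c=\frac12(1-\lambda)\min(v,1-v)$.

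Let $0<\ell\le D$ with $\ell<D_*$, and take $h$ from Lemma 3. Then $h(x_*)\ge I_{K,N,D}(v)$, so Theorem 4 applies to $\lambda h$. It gives a compact set $A$ with $m(A)>(1-\lambda)v$ and $m(X\setminus A^\ell)>(1-\lambda)(1-v)$. Consequently,
$$\text{there are compact sets }A,B\text{ with }m(A)>c,\ m(B)>c,\ d(A,B)\ge\ell.\tag{6.1}$$

*Case $D<D_*$.* Take $\ell=D$ and extend $h$ as a model to a slightly longer interval. The balance point moves continuously. So Theorem 4 still applies and gives (6.1) for some $\ell>D$. This contradicts $d\le D$.

*Case $D=D_*=\infty$.* Choose a compact set of measure greater than $1-c$. It meets both $A$ and $B$, so (6.1) fails for large $\ell$.

*Case $D\ge D_*$, $D_*<\infty$ and $1<N<\infty$.* Apply CD(K,N) with $t=1/2$ to the normalized restrictions of $m$ to $A$ and $B$. The function $\sigma_{1/2}(r)=1/(2\cos(\sqrt\kappa\,r/2))$ is increasing on $[0,D_*)$, so
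$$1\ge\int\rho_{1/2}^{1-1/N}dm\ge2\tau_{1/2}(\ell)\,c^{1/N}.$$
This fails as $\ell\uparrow D_*$.

*Case $D\ge D_*$, $D_*<\infty$ and $N\le0$.* The function $\mathsf s^{N-1}$ is non-integrable at both ends of $(0,D_*)$. Normalize it on intervals exhausting $(0,D_*)$, chosen so that $D_*/2$ is the $v$-quantile. This shows that $I_{K,N,D}(v)=0$, contrary to our assumption. ∎

## 7. Proof of Theorem B

Let $A$ be compact and nonempty, and put $F(t)=m(A^t)$. Since $(A^t)^\varepsilon\subset A^{t+\varepsilon}$, whenever $0<F(t)<m(X)$ we have
$$I(F(t))\le\liminf_{\varepsilon\downarrow0}\frac{F(t+\varepsilon)-F(t)}\varepsilon.\tag{7.1}$$
Suppose that $\varphi$ is continuous and $0<\varphi\le I$ on an interval $[v_0,v_1]\subset(0,m(X))$ containing $m(A)$ and $m(A^\ell)$. Then the monotone function $t\mapsto\int_{v_0}^{F(t)}1/\varphi$ has derivative at least $1$ almost everywhere on $(0,\ell)$. Hence
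$$\ell\le\int_{v_0}^{v_1}\frac1\varphi.\tag{7.2}$$

### Part 1

Let $\varphi$ touch $I_*$ from below at $v\in U$, and suppose that $\varphi\varphi''+(\varphi')^2/(N-1)+K>0$ at $v$. Let $h$ be the model near $0$ with $h(0)=\varphi(v)$ and $(\log h)'(0)=\varphi'(v)$. Define $J$ near $v$ by
$$J\Big(v+\int_0^xh\Big)=h(x).$$
Then $JJ''+(J')^2/(N-1)+K=0$, and $J$ agrees with $\varphi$ to first order at $v$. Thus $J''(v)<\varphi''(v)$, and $0<J<\varphi\le I$ on a punctured neighbourhood of $v$.

Fix a small $\ell>0$. The balance point of $h|_{[\alpha,\alpha+\ell]}$ is negative for $\alpha=-\ell$ and positive for $\alpha=0$. Choose $\alpha$ for which it equals $0$, and put $g_0=\int_\alpha^0h$ and $g_1=\int_0^{\alpha+\ell}h$.

Take sets $E_n$ with $m(E_n)\to v$ and $m^+(E_n)\to I_*(v)=h(0)$. Apply Theorem 4 to $\lambda h$, with $\lambda>1$ close to $1$, and then apply (7.2). For large $n$ this gives
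$$\ell\le\int_{m(E_n)-\lambda g_0}^{m(E_n)+\lambda g_1}\frac1\varphi .$$
Letting $n\to\infty$ and $\lambda\downarrow1$ yields the contradiction
$$\ell\le\int_{v-g_0}^{v+g_1}\frac1\varphi<\int_{v-g_0}^{v+g_1}\frac1J=\ell.$$

### Part 2

Let $N<\infty$. We first record a contraction estimate. For compact $A\ne\emptyset$, $u=d(A,\cdot)$, $0<q<1$ and $0<a<b<\ell<D_*$,
$$m(qa\le u\le qb)\ge\inf_{0<r\le\ell}\tau_q(r)^N\cdot m(a\le u\le b).\tag{7.3}$$

For a point $x$ and a compact set $L\subset\{a\le d(x,\cdot)\le b\}$, we have the usual measure contraction inequality
$$m(Z_q(\{x\}\times L))\ge\inf_{0<r\le\ell}\tau_q(r)^N\,m(L).$$
To obtain it, apply CD(K,N) with $\mu_0$ supported close to $x$ and $\mu_1$ uniform on $L$. Discard the term containing $\rho_0$, use Jensen's inequality, and shrink the support of $\mu_0$ to $x$.

If $A=\{x_1,\dots,x_n\}$, partition $X$ into cells by assigning $y$ to the least $i$ with $d(x_i,y)=u(y)$. If $y$ is in cell $i$, then so is every $q$-point $z$ of $(x_i,y)$. Indeed,
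$$d(x_j,z)\ge d(x_j,y)-d(z,y)\ge d(x_i,z),$$
with strict inequality for $j<i$. The contracted subsets of different cells are therefore disjoint. Summation and inner regularity give (7.3) for finite $A$. For general $A$, take finite subsets whose distance functions lie between $u$ and $u+1/n$, and let $n\to\infty$.

Now let $P=I_*(v)>0$. We may assume $P<\infty$. Fix $0<\eta<1/100$, and let $h$ be the even model near $0$ with $h(0)=(1+\eta)P$. Its balance point on $[-\ell/2,\ell/2]$ is $0$. Choose $\ell<\eta$ so small that
$$\int_0^{\ell/2}h\le(1+2\eta)\frac{P\ell}2,\qquad I\ge(1-\eta)P\ \text{ on }[v-P\ell,v+P\ell]\subset(0,m(X)).$$

Choose $E$ with $|m(E)-v|\le\eta P\ell/2$ and $m^+(E)<h(0)$. Theorem 4 gives $A$ such that $F(t)=m(A^t)$ satisfies
$$|F-v|\le(1+3\eta)P\ell/2\quad\text{on }(0,\ell].$$
By (7.1), $F'\ge(1-\eta)P$ almost everywhere. It follows that
$$F(\ell/4)<v<F(3\ell/4),\qquad \int_0^\ell\big(F'-(1-\eta)P\big)\le4\eta P\ell.$$

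The last integrand is nonnegative. So for each $t\in[\ell/4,3\ell/4]$ there is $q\in[1-4\sqrt\eta,1)$ such that $F'(qt)$ exists and is at most $(1+4\sqrt\eta)P$. By (7.3),
$$\limsup_{\varepsilon\downarrow0}\frac{F(t+\varepsilon)-F(t)}\varepsilon\le\frac{(1+4\sqrt\eta)P}{\inf_{0<r\le\ell}\tau_q(r)^N}=P+o(1)\qquad(\eta\to0),$$
uniformly in $t$.

In particular the left-continuous function $F$ is continuous on $[\ell/4,3\ell/4]$, so it takes the value $v$ there. By (7.1), $I(v)\le P+o(1)$. Letting $\eta\to0$ gives $I(v)=I_*(v)$.

### Part 3

Lowering $K$, we may assume that $D_*=\infty$. Suppose $I_*(v)=0$. Apply Theorem 4 to small multiples of a fixed model on $[0,\ell]$. For all $\ell,\eta>0$ we obtain a compact set $A$ with
$$|m(A)-v|<\eta,\qquad m(A^\ell\setminus A)<\eta.$$

If $m(X)<\infty$, this contradicts tightness, as in the second case of §6.

If $m(X)=\infty$ and $d$ is symmetric, then $X$ is an unbounded length space [S]. Take $\ell=3$ and a point at distance $2$ from $A$. Its open unit ball lies in $A^3\setminus A$, so it has measure less than $\eta$. Hence $\inf_xm(B(x,1))=0$. ∎

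## 8. Proof of Corollary C

This is the classical rearrangement argument. The space is bounded by the Bonnet–Myers theorem [S], and we may assume $f\ge0$. Let $\nu$ be the normalized measure $\sin^{N-1}t\,dt$ on $[0,\pi]$, and let $I_0=I_{N-1,N,\infty}$. Thus $I_0(\nu[0,t])$ is the density of $\nu$ at $t$.

For Lipschitz $g\ge0$ one has $\int_0^\infty m^+(\{g\ge t\})\,dt\le\int\operatorname{lip}g\,dm$ [ADG, Lemma 3.2]. Apply this to truncations of $f$ at levels strictly between $a$ and $b$, and use Theorem A. We get
$$\int_a^bI_0(m\{f\ge t\})\,dt\le\int_{\{a<f<b\}}\operatorname{lip}f\,dm .$$

Let $f^*$ be the decreasing rearrangement of $f$ on $(0,1)$. For $0<v<v'<1$ take $a=f^*(v')$ and $b=f^*(v)$. Then $m\{a<f<b\}\le v'-v$, and $m\{f\ge t\}\in[v,v']$ for $a<t<b$. The Cauchy–Schwarz inequality gives
$$\frac{(f^*(v)-f^*(v'))^2}{v'-v}\,\min_{[v,v']}I_0^2\le\int_{\{a<f<b\}}(\operatorname{lip}f)^2dm .$$

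Hence $g(t)=f^*(\nu[0,t])$ is Lipschitz and equimeasurable with $f$. Summing over fine partitions gives $\int(g')^2d\nu\le\int(\operatorname{lip}f)^2dm$. The asserted inequality is known on $([0,\pi],\nu)$ [BGL, §6.8], and applying it to $g$ completes the proof. ∎
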